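\documentclass[english,11pt]{smfart}
\usepackage{amsmath,amssymb,smfthm}
\usepackage{mathrsfs}

\newcommand{\wassd}{\mathop\mathrm{W}\nolimits}
\newcommand{\cost}{\mathop\mathrm{T}\nolimits}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Distortion of Wasserstein spaces]{Super-polylogarithmic distortion of
Wasserstein spaces over the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Configurations of $n$ points on a planar grid of side $n$, with the Wasserstein
distance of exponent $1$, embed into $L^1$ with distortion $O(\log n)$. We prove
that for every exponent $p\in(1,2]$, in particular for the quadratic cost, any
embedding into $L^1$ or into a Hilbert space has distortion at least
$\exp(c\sqrt{\log n})$. Earlier lower bounds were powers of $\log n$.

The first part establishes an inequality for families of spectral measures on a
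recursive planar network. It rests on a forced transfer of mass from low to high
frequencies, with a definite gain at each generation.

The second part realizes this network inside the Wasserstein space of the square.
Besides the distortion bound, we obtain that the quadratic Wasserstein space of a
manifold of dimension at least $2$ has no embedding into a Hilbert cube that is
bi-Lipschitz up to logarithmic factors, and that planar Wasserstein distances of
exponent $p\in(1,2]$ have no sketch of polylogarithmic size and approximation.
\end{abstract}

\maketitle

\section{Introduction}

Kloeckner \cite{Kloeckner} measured the size of the quadratic Wasserstein space
of a compact $d$-manifold by comparing it with Hilbert cubes: it contains
bi-Lipschitz copies of cubes whose critical parameters approach its own, which is
$d$. As far as size is concerned, this space thus resembles a compact subset of
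$\ell^2$. We study the comparison in the other direction. How much must a
Wasserstein space be distorted, at a given resolution, to fit in a Hilbert space
or in $L^1$?

\subsection{Distortion of point configurations}

Let $I=[0,1]$ and let $\mathscr{W}_p(I^2)$ be the space of probability measures
on the square, with the Wasserstein distance $\wassd_p$ (see Section
\ref{sec:recalls}). Denote by $\mathscr{A}_n$ the finite set of measures
$\frac1n\sum_{i=1}^n\delta_{z_i}$ with all $z_i$ in the grid
$\{\frac1n,\frac2n,\dots,1\}^2$. A map between metric spaces has
\emph{distortion} at most $\Delta$ if, after a rescaling, it multiplies every
distance by a factor in $[1/\Delta,1]$.

For $p=1$, Charikar \cite{Charikar} and Indyk and Thaper \cite{IT} embedded the
measures on this grid into $L^1$ with distortion $O(\log n)$. Naor and Schechtman
\cite{NS} showed that the distortion must be unbounded, and Gartland and
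Ostrovskii \cite{GO} that the order $\log n$ is optimal.

Much less is known for $p>1$. Andoni, Naor and Neiman \cite{ANN} proved that
$\mathscr{W}_p(\mathbb{R}^3)$ contains the $1/p$-snowflake of every finite metric
space almost isometrically. For $p=2$ and in dimension three, this leads to a
lower bound of order $\sqrt{\log n}$ \cite{ANN16}. In the plane, a result of
Austin and Naor quoted in \cite{ANN} excludes a bi-Lipschitz embedding of
$\mathscr{W}_2(\mathbb{R}^2)$ into $L^1$. On the positive side, there are
Almgren's bi-Lipschitz embeddings of $n$-point configurations, with constants
depending on $n$ \cite{Almgren}, bi-H\"older embeddings of the whole space
\cite{DM}, and embeddings of large subsets \cite{LM}. These results leave open
whether the quadratic cost admits, like the linear one, an embedding of
polylogarithmic distortion. Our main result is that it does not.

\begin{theo}\label{theo:main}
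For every $p\in(1,2]$ there is $c>0$ such that, for all large $n$, every
embedding of $(\mathscr{A}_n,\wassd_p)$ into $L^1$ has distortion at least
\[\exp\big(c\sqrt{\log n}\big).\]
\end{theo}

Since $\ell^2$ embeds isometrically into $L^1$, the same bound holds for Hilbert
targets. In particular it applies to any version of Almgren's embedding of the
quotient of $(\mathbb{R}^d)^n$ by permutations, as soon as $d\ge2$.

Neither $p>1$ nor $d\ge 2$ can be relaxed: the case $p=1$ was recalled above, and
quantile functions embed $\mathscr{W}_p(I)$ isometrically into $L^p$, hence into
$L^1$. We leave aside $p>2$, where $n$-point configurations contain balls of
$\ell_p^n$ and cotype is already an obstruction. No matching upper bound is proved
here.

Throughout, $p\in(1,2]$ is fixed. The letters $c,C$ denote positive constants
that depend only on $p$ and may change from line to line.

\subsection{Maps to a Hilbert space at a given scale}

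Theorem \ref{theo:main} follows from two statements on the whole Wasserstein
space. In both of them $H$ is any Hilbert space, and $r$ is any positive number
below a threshold depending only on $p$.

\subsubsection{Comparison with Hilbert cubes}

\begin{theo}\label{theo:holder}
Let $F:\mathscr{W}_p(I^2)\to H$ satisfy
$\|F(\mu)-F(\mu')\|^2\le\wassd_p(\mu,\mu')^p$ for all $\mu,\mu'$. For all small
$r$ there are $\mu,\mu'$ such that
\[\wassd_p(\mu,\mu')\ge r\quad\mbox{and}\quad
\|F(\mu)-F(\mu')\|^2\le r^p\,e^{-c\sqrt{\log(1/r)}}.\]
\end{theo}

\begin{coro}\label{coro:cubes}
Let $X$ be a Polish metric space containing a bi-Lipschitz copy of $I^2$, for
example a Riemannian manifold of dimension at least $2$. Suppose that a Lipschitz
map $F:\mathscr{W}_2(X)\to H$ satisfies
$\|F(\mu)-F(\mu')\|\ge\omega(\wassd_2(\mu,\mu'))$ with $\omega$ non-decreasing.
Then, as $r\to0$,
\[\omega(r)=O\big(r\,e^{-c\sqrt{\log(1/r)}}\big).\]
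\end{coro}

So the embeddings of Hilbert cubes in \cite{Kloeckner} have no converse, even if
one allows cubes of any size and the loss of any power of $\log(1/r)$.

\subsubsection{Sketches}

The second statement requires no regularity of the map.

\begin{theo}\label{theo:threshold}
Let $r$ be small and let $F:\mathscr{W}_p(I^2)\to H$ satisfy
$\|F(\mu)-F(\mu')\|\le1$ whenever $\wassd_p(\mu,\mu')\le r$. Then there are
$\mu,\mu'$ such that
\[\wassd_p(\mu,\mu')\ge r\,e^{c\sqrt{\log(1/r)}}\quad\mbox{and}\quad
\|F(\mu)-F(\mu')\|\le C.\]
\end{theo}

This rules out more than embeddings. Given $B,\Delta\ge1$, say that
$\mathscr{A}_n$ has a \emph{$(B,\Delta)$-protocol} if the following holds for
every $\rho>0$: two parties who share random bits, and hold respectively $\mu$ and
$\mu'$ in $\mathscr{A}_n$, can distinguish $\wassd_p(\mu,\mu')\le\rho$ from
$\wassd_p(\mu,\mu')>\Delta\rho$ by exchanging $B$ bits, with error probability at
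most $1/9$. A sketch of $B$ bits with approximation $\Delta$ is a special case.

\begin{coro}\label{coro:sketch}
If $n$ is large and $\mathscr{A}_n$ has a $(B,\Delta)$-protocol, then
$B\Delta\ge\exp(c\sqrt{\log n})$.
\end{coro}

For comparison, \cite{ANN16} excludes sketches of constant size and constant
approximation for $\mathscr{W}_2(\mathbb{R}^3)$.

\subsection{A frequency obstruction}

We draw a network in the plane and put variable masses at its vertices. A map to a
Hilbert space can be decomposed into characters of these masses, whose frequencies
are potentials on the network. As in \cite{ANN}, a curve carrying mass serves as a
wire, through which transport is cheap. The point here is that wires are themselves
made of mass, so that they can be switched on and off at a controlled cost.

Each rod of the network is doubled by many chains of eleven smaller rods. Wires
can fold a chain in three ways, and each of them leaves it with effective length
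three. Low frequencies cannot notice the folding of one chain, since it is cheap
to change. Yet the potentials must follow the foldings on average, since all the
wires together conduct well. Higher frequencies have to make up the difference,
and one finds that some small rod inherits a proportion $4/11$ of the spectral
mass of its parent, where the geometry accounts for $1/3$ only. After $J$
generations the discrepancy is exponential in $J$, while the network has size
$\exp(O(J^2))$.

Besides the wires of \cite{ANN}, we borrow the use of Fourier analysis against
embeddings \cite{AMM,KN} and the recursive substitution of edges familiar from
diamond graphs \cite{NR}. The passage from Theorem \ref{theo:threshold} to
Corollary \ref{coro:sketch} follows the scheme of \cite{AKR,ANN16}.

\part{A frequency obstruction}

\section{Networks and spectral families}

\subsection{Spectral families}

A \emph{network} is a finite connected oriented multigraph $(V,E)$ without loops,
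with a base vertex $o$ and a distinguished set of edges called \emph{short}. A
\emph{potential} is a function $\psi:V\to\mathbb{R}$ with $\psi(o)=0$. Potentials
form a Euclidean space $\Psi=\mathbb{R}^{V\setminus\{o\}}$. For an edge $e$ from
$e^-$ to $e^+$ and for $D\subset E$, define linear forms on $\Psi$ by
\[y_e(\psi)=\psi(e^+)-\psi(e^-),\qquad y_D=\sum_{e\in D}y_e.\]
A \emph{setting} is an element $u\in[0,1]^E$. Later, $u_e$ will be the density of
a wire laid along $e$.

\begin{defi}\label{defi:spectral}
A \emph{spectral family} with parameter $A$ consists of non-negative functions
$f_u\in L^2(\Psi)$, indexed by all settings, such that the finite measures
$\nu_u=f_u^2\,d\psi$ satisfy, for all $\lambda>0$ and $D\subset E$:
\begin{itemize}
\item[(a)] $\nu_u(|y_D|>\lambda)\le|D|/\lambda$ if all edges of $D$ are short;
\item[(b)] $\nu_u(|y_D|>\lambda)\le A|D|\,\theta^{1-p}\lambda^{-p}$ if
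$u\ge\theta>0$ on $D$;
\item[(c)] $\|f_u-f_{u'}\|_2^2\le A\|u-u'\|_1$ for all settings $u,u'$.
\end{itemize}
\end{defi}

\subsection{The folding network}

Let $J$ be a positive multiple of $16$ and set
\[L=3^J,\qquad A=L^3,\qquad q=\lceil 1/(p-1)\rceil,\qquad b=2q+6.\]

A \emph{chain} has vertices $v_0,\dots,v_{11}$ and two kinds of edges. For
$1\le t\le11$, its \emph{rod} number $t$ goes from $v_{t-1}$ to $v_t$. For
$0\le k\le11$, its \emph{link} number $k$ goes from $v_{k-1}$ to $v_{k+1}$, where
$v_{-1}=v_0$ and $v_{12}=v_{11}$. If $y_1,\dots,y_{11}$ are the forms of the rods
and $y_0=y_{12}=0$, then the form of link $k$ is $y_k+y_{k+1}$.

The network $\Gamma_J$ is built from a single rod $e_0$, of generation $0$, whose
initial vertex is $o$. To every rod $e$ of generation $j<J$ we attach new chains
with $v_0=e^-$ and $v_{11}=e^+$. Each chain has a \emph{weight}, and we attach
$A^{32b}$ chains of weight $A^{-k}$ for each integer $1\le k\le 32bJ$. The rods
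of these chains have generation $j+1$ and are the \emph{children} of $e$. The rod
$e$ itself is kept. The short edges are the rods of generation $J$.

A chain can be drawn along a segment, with its even links on one side and its odd
links on the other. By drawing the chains attached to a rod side by side and close
to that rod, one sees that $\Gamma_J$ is planar. Each rod has at most $e^{CJ}$
children, so that
\begin{equation}\label{eq:size}
\log|E|\le CJ^2.
\end{equation}

A chain can be put in three \emph{states} $s\in\mathbb{Z}/3\mathbb{Z}$. In state
$s$, link $k$ is \emph{open} if $k\equiv s$ or $k\equiv s-1$; thus eight links
are open. Of the two links $t-1$ and $t$ that span rod $t$, both are open if
$t\equiv s$, and exactly one is open otherwise. For a chain attached to $e$, we
therefore have
\begin{equation}\label{eq:fold}
\sum_{t=1}^{11}y_t=y_e
\qquad\mbox{and}\qquad
\sum_{g\ \mathrm{open}}y_g=y_e+\sum_{t\equiv s}y_t.
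\end{equation}

Let $\bar s$ assign a state to each chain, and let $z$ assign a number in $[0,1]$
to each rod. We denote by $u(\bar s,z)$ the setting equal to $z$ on the rods, to
the weight of the chain on each open link, and to $0$ on the other links.

\begin{lemm}\label{lemm:height}
For every $\bar s$ there is a potential $h:V\to[0,L]$ such that $y_{e_0}(h)=L$,
$y_g(h)=0$ for all open links $g$, and $|y_e(h)|\le1$ for all short edges $e$.
\end{lemm}

\begin{proof}
Define $h$ one generation after the other. Consider a chain in state $s$, attached
to a rod along which $h$ has increment $\delta$. There are three indices
$t\equiv s$ in $\{2,\dots,10\}$. For each of them, give the rods $t-1,t,t+1$ the
increments $\delta/3,-\delta/3,\delta/3$. Give the two remaining rods the
increment $0$.

These increments add up to $\delta$, and their partial sums lie between $0$ and
$\delta$. Each open link spans either two opposite increments or only zero
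increments. Finally, increments in generation $j$ are at most $3^{J-j}$ in
absolute value.
\end{proof}

In other words, the ends of $e_0$ stay at distance at least $L$ whatever the
states. The goal of this part is to show that a spectral family sees them much
closer.

\begin{theo}\label{theo:network}
For every spectral family on $\Gamma_J$ with parameter $A$, there is $\bar s$ such
that
\[\int(1-\cos y_{e_0})\,d\nu_{u(\bar s,0)}\le CJ\,2^{-J/16}L.\]
\end{theo}

We fix such a family until the end of Section \ref{sec:growth}.

\section{Estimation tools}

We need a tail bound for all rods, a stability bound for low frequencies, and a
bound showing that wires suppress high frequencies.

\begin{lemm}\label{lemm:tools}
Let $u,u'$ be settings and $\lambda>0$.
\begin{itemize}
\item[(i)] For every rod $e$, we have $\nu_u(|y_e|>\lambda)\le A/\lambda$ and
$\int\min(|y_e|,\lambda)^2\,d\nu_u\le2A\lambda$.
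\item[(ii)] If $\varphi$ is measurable and $|\varphi|\le\min(|y_e|,\lambda)$ for
some rod $e$, then
\[\left|\int\varphi\,d\nu_u-\int\varphi\,d\nu_{u'}\right|
\le3A\sqrt{\lambda\|u-u'\|_1}.\]
\item[(iii)] Suppose that $u\ge\theta$ on $D$, that $|D|\le8N$ and that
$N\theta\lambda\ge A^q$. Then $Z=y_D/N$ satisfies
$\int_{|Z|>\lambda}|Z|\,d\nu_u\le C$.
\end{itemize}
\end{lemm}

\begin{proof}
If $e$ has generation $j$, then $y_e=y_D$ for a path $D$ of $11^{J-j}\le A$ short
edges. Hence (a) gives the first bound of (i), and the second follows by
integration.

For (ii), the Cauchy--Schwarz inequality bounds the difference by
\[\|f_u-f_{u'}\|_2\big(\|\varphi f_u\|_2+\|\varphi f_{u'}\|_2\big)
\le\sqrt{A\|u-u'\|_1}\cdot2\sqrt{2A\lambda}.\]

For (iii), condition (b) gives $\nu_u(|Z|>t)\le8A(N\theta)^{1-p}t^{-p}$ for all
$t>0$. The integral is thus at most $\frac{8p}{p-1}A(N\theta\lambda)^{1-p}$, and
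we have $q(p-1)\ge1$.
\end{proof}

\section{Growth along the generations}\label{sec:growth}

\subsection{From a rod to one of its children}

A random setting $u=u(\bar s,z)$ is said to be \emph{free below} a rod $e$ if:
\begin{itemize}
\item $z$ is deterministic and vanishes on all strict descendants of $e$;
\item the states of the chains are independent, and each is either deterministic
or uniform;
\item the chains attached to $e$ or to its descendants have uniform states.
\end{itemize}
Given such a setting and integers $a\ge-1$ and $w\ge1$, the \emph{mass of $e$ in
the window $(a,w)$} is
\[m(e,u;a,w)=\esp\int|y_e|\,\one_{\{A^a<|y_e|\le A^{a+w}\}}\,d\nu_u.\]

The next statement is the heart of the paper. Note that its constant $C$ does not
depend on $J$.

\begin{prop}\label{prop:step}
Let $e$ be a rod of generation less than $J$ and let $u^0$ be free below $e$.
Assume $w\le31b$ and $a+w+3\le32bJ$. Then there are a child $e'$ of $e$ and a
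random setting $u'$, free below $e'$, such that
\[m(e',u';a+w,w+b)\ge\frac4{11}\,m(e,u^0;a,w)-C.\]
\end{prop}

\begin{proof}
Write $y=y_e$ and set
\[\tau=A^{a+w},\qquad\theta=\frac1{A^3\tau},\qquad N=A^{w+q+4},\qquad
\kappa=\frac1{A^2N\tau}.\]
Let $\sigma=\operatorname{sign}(y)\one_{\{A^a<|y|\le\tau\}}$, so that the mass of
$e$ is $\esp\int\sigma y\,d\nu_{u^0}$. By the assumptions on $a$ and $w$, we can
select $N$ chains of weight $\theta$ attached to $e$. Let $s_i$ be the state of
the $i$-th one and $y_{i,t}$ the form of its rod number $t$.

\emph{Step 1: laying thin wires on the children.} Let $u$ be obtained from $u^0$
by changing the value on the $11N$ rods of the selected chains from $0$ to
$\kappa$. Then $\|u-u^0\|_1=11/(A^2\tau)$, and $|\sigma y|\le\min(|y|,\tau)$.
Putting $\bar\nu=\esp\,\nu_u$, we get from Lemma \ref{lemm:tools}(ii)
\begin{equation}\label{eq:step1}
m:=\int\sigma y\,d\bar\nu\ge m(e,u^0;a,w)-10.
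\end{equation}
Moreover $A^q/\kappa=\tau A^{w+b}$. Hence Lemma \ref{lemm:tools}(iii), applied to
a single rod, gives for every value of $u$
\begin{equation}\label{eq:ceiling}
\int_{|y_{i,t}|>\tau A^{w+b}}|y_{i,t}|\,d\nu_u\le C.
\end{equation}
In particular, all the integrals below are finite.

\emph{Step 2: potentials follow the foldings on average.} For a given value of
$u$, let $D$ be the set of the $8N$ open links of the selected chains. By
\eqref{eq:fold},
\[Z:=\frac{y_D}N=y+\frac1N\sum_{i=1}^N\sum_{t\equiv s_i}y_{i,t}.\]
Since $N\theta A^{a-1}=A^q$, parts (i) and (iii) of Lemma \ref{lemm:tools} yield
\[\int\sigma Z\,d\nu_u\le A^{a-1}\nu_u(|y|>A^a)+\int_{|Z|>A^{a-1}}|Z|\,d\nu_u
\le C.\]
Let $\nu^{i,t}=\esp(\nu_u\mid s_i\equiv t)$. Taking expectations, we obtain
\[m+\frac1{3N}\sum_{i=1}^N\sum_{t=1}^{11}\int\sigma y_{i,t}\,d\nu^{i,t}\le C.\]
We fix an index $i$ for which the inner sum is least, and drop it from the
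notation. Thus
\begin{equation}\label{eq:step2}
3m+\sum_{t=1}^{11}\int\sigma y_t\,d\nu^t\le C.
\end{equation}

\emph{Step 3: low frequencies ignore the folding.} Let
$\Omega=\{\max_t|y_t|>A\tau\}$. By Lemma \ref{lemm:tools}(i), $\Omega$ has measure
at most $11/\tau$ for each $\nu_u$, hence also for $\bar\nu$ and each $\nu^t$.

The function $\sigma y_t\one_{\Omega^c}$ is bounded in absolute value by
$\min(|y_t|,A\tau)$. Changing the state of our chain changes $u$ by $8\theta$ in
$\ell^1$ norm. By Lemma \ref{lemm:tools}(ii), this changes the integral of that
function by at most $3A\sqrt{8A\tau\theta}\le9$. As the states are independent, it
follows that
\[\int_{\Omega^c}\sigma y_t\,d\nu^t\ge\int_{\Omega^c}\sigma y_t\,d\bar\nu-9.\]
We sum over $t$, and use $\sum_ty_t=y$ and $\sigma y\le\tau$:
\[\sum_{t=1}^{11}\int_{\Omega^c}\sigma y_t\,d\nu^t
\ge\int_{\Omega^c}\sigma y\,d\bar\nu-99\ge m-110.\]
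Subtracting this from \eqref{eq:step2} gives
\begin{equation}\label{eq:step3}
4m\le\sum_{t=1}^{11}\int_\Omega|y_t|\,d\nu^t+C.
\end{equation}

\emph{Step 4: locating the new mass.} In the integral
$\int_\Omega|y_t|\,d\nu^t$, the region $|y_t|\le\tau$ contributes at most
$\tau\nu^t(\Omega)\le11$. The region $|y_t|>\tau A^{w+b}$ contributes at most $C$
by \eqref{eq:ceiling}. So \eqref{eq:step3} provides an index $t$ with
\[\int|y_t|\,\one_{\{\tau<|y_t|\le\tau A^{w+b}\}}\,d\nu^t\ge\frac4{11}m-C.\]
Let $e'$ be rod number $t$ of our chain, and let $u'$ be $u$ conditioned on this
chain being in state $t$ modulo $3$. Then $u'$ is free below $e'$, and the
left-hand side is $m(e',u';a+w,w+b)$. We conclude with \eqref{eq:step1}.
\end{proof}

\subsection{Proof of Theorem \ref{theo:network}}

Each use of Proposition \ref{prop:step} widens the window. We compensate by
halving the window every sixteen generations, which is affordable because
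$(12/11)^{16}>4$.

Start with the rod $e_0$, the setting $u(\bar s,0)$ with all states independent and
uniform, and the window $(-1,16b)$. Call $m_0$ the corresponding mass. A
\emph{round} consists in applying Proposition \ref{prop:step} sixteen times, which
produces a window $(a,32b)$, and then keeping whichever of $(a,16b)$ and
$(a+16b,16b)$ has the larger mass.

At generation $j<J$, the proposition is used with $w\le31b$ and
\[a\le-1+31bj+16b\lfloor j/16\rfloor\le32bj-1,\]
so that its assumptions are satisfied. If $m_k$ is the mass after $k$ rounds, then
\[m_{k+1}\ge\frac12\left(\frac4{11}\right)^{16}m_k-C\ge\frac2{3^{16}}\,m_k-C.\]
Summing a geometric series, we get $m_0\le2^{-J/16}L\,(m_{J/16}+C)$. The last rod
is short, so condition (a) of Definition \ref{defi:spectral} gives
$m_{J/16}\le1+16b\log A\le CJ$. Hence $m_0\le CJ2^{-J/16}L$.

Finally, for every real $y$,
\[1-\cos y\le\tfrac12\min(|y|,A^{-1})^2+|y|\one_{\{A^{-1}<|y|\le A\}}
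+2\cdot\one_{\{|y|>A\}}.\]
With Lemma \ref{lemm:tools}(i), this shows that
$\esp\int(1-\cos y_{e_0})\,d\nu_{u(\bar s,0)}\le m_0+3$. Some $\bar s$ does at
least as well as the average, and Theorem \ref{theo:network} is proved.

\part{Distortion of Wasserstein spaces}

\section{Wasserstein spaces}\label{sec:recalls}

We refer to \cite{Villani} for background. If $\mu,\mu'$ are compactly supported
measures of the same finite mass in the plane, their transport cost is
\[\cost(\mu,\mu')=\inf_\Pi\int|z-z'|^p\,\Pi(dz\,dz'),\]
where $\Pi$ runs over the measures with marginals $\mu$ and $\mu'$. On probability
measures, $\wassd_p=\cost^{1/p}$. The space $\mathscr{W}_p(I^2)$ is compact and
geodesic.

The cost is subadditive under sums of measures. If
$|h(z)-h(z')|\le|z-z'|^p$ on the union of the supports, then
$\cost(\mu,\mu')\ge\int h\,d(\mu'-\mu)$. The effect of a wire is described by the
following bound.

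\begin{lemm}\label{lemm:wire}
Let $\gamma$ be the length measure on a polygonal arc of length $\ell$ from $z$ to
$z'$. For all $t\ge0$ and $\theta>0$,
\[\cost(\theta\gamma+t\delta_z,\ \theta\gamma+t\delta_{z'})
\le\ell\,t^p\theta^{1-p}.\]
\end{lemm}

\begin{proof}
Use the monotone coupling along the arc. Measured in arc length, its displacements
lie in $[0,t/\theta]$ and have integral $t\ell$.
\end{proof}

We shall also use three known facts about maps to Hilbert spaces. The first two are
consequences of Schoenberg's theory \cite{Schoenberg}.

First, the square root of the distance of $L^1$ is a Hilbert distance.

Second, for every $K>0$ there is a map $\Phi_K$ from $H$ to another Hilbert space
with
$\langle\Phi_K(\alpha),\Phi_K(\beta)\rangle=\frac K2e^{-\|\alpha-\beta\|^2/K}$. It
satisfies $\|\Phi_K\|^2=K/2$ and
\begin{equation}\label{eq:gauss}
\tfrac12\min(\|\alpha-\beta\|^2,K)\le\|\Phi_K(\alpha)-\Phi_K(\beta)\|^2
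\le\min(\|\alpha-\beta\|^2,K).
\end{equation}

Third, $\mathscr{W}_p(\mathbb{R}^2)$ has Markov type $p$ for $p\in(1,2]$
\cite{ANN,Zolotov}. Equivalently, the metric $\wassd_p^{p/2}$ has Markov type $2$.
By Ball's theorem \cite{Ball}, Hilbert-valued Lipschitz maps on subsets of a space
of Markov type $2$ extend to the whole space, with a loss controlled by the Markov
type constant. In our setting this reads as follows.

\begin{prop}\label{prop:ball}
Let $Y\subset\mathscr{W}_p(I^2)$. Every map $F:Y\to H$ with
$\|F(\mu)-F(\mu')\|^2\le\wassd_p(\mu,\mu')^p$ extends to a map on
$\mathscr{W}_p(I^2)$ with $\|F(\mu)-F(\mu')\|^2\le C\wassd_p(\mu,\mu')^p$.
\end{prop}

\section{Embedding networks}

Consider a planar network with $M$ edges and a number $L\ge1$. Put $R=2ML$ and
$Q=[-R,R]^{V\setminus\{o\}}$. For $D\subset E$, let $\xi_D$ be the integer vector
defined by $\langle\psi,\xi_D\rangle=y_D(\psi)$.

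\begin{prop}\label{prop:board}
There are measures $\mu_{u,x}$ in the plane, indexed by the settings $u$ and the
points $x\in Q$ and continuous in $x$, with the following properties. They have a
common mass $m_*$ and lie in a common square of side $S$, with
$m_*,S\le(2ML)^C$. Moreover, whenever all the points involved are in $Q$:
\begin{itemize}
\item[(i)] $\cost(\mu_{u,x},\mu_{u,x+t\xi_D})\le2|D||t|$ if all edges of $D$ are
short;
\item[(ii)] $\cost(\mu_{u,x},\mu_{u,x+t\xi_D})\le2L|D||t|^p\theta^{1-p}$ if
$u\ge\theta>0$ on $D$;
\item[(iii)] $\cost(\mu_{u,x},\mu_{u',x})\le L^3\|u-u'\|_1$;
\item[(iv)] $\cost(\mu_{u,x},\mu_{u,x'})\ge\langle h,x'-x\rangle$ for every
potential $h:V\to[0,L]$ such that $y_e(h)=0$ when $u_e>0$ and $|y_e(h)|\le1$ when
$e$ is short.
\end{itemize}
\end{prop}

The rest of this section proves this proposition.

\subsection{Drawing the network}

Insert a new vertex on each edge. This gives a simple planar graph with at most
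$2M+1$ vertices. By \cite{FPP}, it has a planar drawing by straight segments with
integer endpoints in a square of side $4M$. Dilate the drawing by $3$. For each
original edge, cut one of its two segments into three equal segments, and call the
middle one the \emph{slot} of this edge.

All segments now have integer endpoints and length less than $17M$. Two disjoint
ones are therefore at distance at least $1/(17M)$: this distance is either a
distance between integer points, or a non-zero integer determinant divided by the
length of a segment. Dilate again by $17ML$. The drawing then lies in a square of
side $S=204M^2L$, disjoint segments are at distance at least $L$, and each slot
has length at least $L$.

In the slot of $e$, choose a subsegment of length $\ell_e$, called the \emph{gap}
of $e$, where $\ell_e=1$ if $e$ is short and $\ell_e=L$ otherwise. The arc
representing $e$ consists of three pieces: the gap and two \emph{leads}. The leads
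have total length at most $3S$.

Let $\rho=2R(3S)^{1/(p-1)}$. The edge $e$ carries a measure $\mu^e_u$, made of:
\begin{itemize}
\item the linear density $\rho$ on the leads and $u_e$ on the gap;
\item an atom of mass $(1-u_e)\ell_e$ at the initial point of the gap;
\item an atom of mass $2R$ at each end of the arc and at each end of the gap.
\end{itemize}
For $x\in Q$, put $x_o=-\sum_{v\neq o}x_v$, so that $|x_v|\le MR$ for all $v\in V$.
Define
\[\mu_{u,x}=\sum_{e\in E}\mu^e_u+\sum_{v\in V}(MR+x_v)\delta_v.\]
Its mass does not depend on $(u,x)$ and is at most $(2ML)^C$.

\subsection{Estimating the costs}

For (i) and (ii) we may assume $t\ge0$, by symmetry, and $\xi_D\neq0$. As $\xi_D$
is an integer vector, we then have $t\le2R$. Moreover
\[\mu_{u,x+t\xi_D}-\mu_{u,x}=t\sum_{e\in D}(\delta_{e^+}-\delta_{e^-}).\]
On each of the three pieces of each $e\in D$, transfer a mass $t$ from the initial
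point to the final point. The atoms of mass $2R$ supply this mass, so that the
transfers use disjoint parts of the measure and their costs add up.

By Lemma \ref{lemm:wire}, the two leads of $e$ cost at most
\[3S\,t^p\rho^{1-p}=t^p(2R)^{1-p}\le\min(t,t^p).\]
If $e$ is short, its gap costs at most $t$, by a direct jump. If $u_e\ge\theta$,
its gap costs at most $Lt^p\theta^{1-p}$, by Lemma \ref{lemm:wire}. Since
$\theta\le1$, this proves (i) and (ii).

To change $u_e$ into $u'_e$, one moves a mass $|u_e-u'_e|\ell_e$ over a distance at
most $\ell_e$. This proves (iii).

For (iv), extend $h$ to a set containing both supports. On each closed lead, give
it the value it has at the adjacent vertex of $V$. On a gap with $u_e>0$, give it
the common value of the two leads. It is enough to check that
$|h(z)-h(z')|\le|z-z'|^p$.

This is clear if $|z-z'|\ge L$. Otherwise $z$ and $z'$ lie on segments that meet.
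If neither segment is a slot, then $h$ is constant on both and $h(z)=h(z')$. If one
is the slot of $e$, the other is the same slot or one of its two collinear
neighbours. In that case $h(z)\neq h(z')$ implies that $u_e=0$ and that the gap of
$e$ lies between $z$ and $z'$. Then
\[|h(z)-h(z')|=|y_e(h)|\le\ell_e\le\ell_e^p\le|z-z'|^p,\]
which completes the proof of Proposition \ref{prop:board}.

\section{Non-embedding results}

\subsection{Proof of Theorem \ref{theo:holder}}

We apply Proposition \ref{prop:board} to $\Gamma_J$ with $L=3^J$, and turn the map
$F$ into a spectral family.

\subsubsection{Rescaling}

By \eqref{eq:size}, we have $\log(m_*S^p)\le C_1J^2$ for a constant $C_1$. Given a
small $r$, let $J$ be the largest multiple of $16$ such that
$C_1J^2\le\log(1/r)$. There is then $S'\ge S$ with $m_*(S')^p=Lr^{-p}$. Divide
masses by $m_*$ and lengths by $S'$. This turns $\mu_{u,x}$ into a probability
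measure $\tilde\mu_{u,x}$ on $I^2$, and it multiplies all costs by $r^p/L$.

Define
\[F_u(x)=\Phi_L\big(\sqrt{L}\,r^{-p/2}F(\tilde\mu_{u,x})\big).\]
This map is continuous in $x$. It satisfies $\|F_u(x)\|^2=L/2$ and
\begin{equation}\label{eq:lip}
\|F_u(x)-F_{u'}(x')\|^2\le\cost(\mu_{u,x},\mu_{u',x'}).
\end{equation}

\subsubsection{The spectral family}

Let $\chi(x)=\prod_{v\neq o}R^{-1/2}\cos(\pi x_v/2R)$ on $Q$, and $\chi=0$ outside
$Q$. We have $\|\chi\|_2=1$, and the derivative of $\chi$ along a vector $\xi$ has
$L^2$ norm $\pi|\xi|/(2R)$. Therefore
\begin{equation}\label{eq:cutoff}
\|\chi(\cdot+\xi)-\chi\|_2\le2\min(1,|\xi|/R).
\end{equation}

Let $G_u=\chi F_u$, extended by $0$, and let $\widehat{G_u}$ be its unitary Fourier
transform, with values in the complexified Hilbert space. We claim that
\[f_u(\psi)=\tfrac14\big\|\widehat{G_u}(\psi)\big\|\]
is a spectral family with parameter $A=L^3$.

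Condition (c) follows from Plancherel's formula, \eqref{eq:lip} and Proposition
\ref{prop:board}(iii). For the other two, use Plancherel's formula and the fact
that $\|F_u\|$ is constant:
\begin{equation}\label{eq:plancherel}
\begin{split}
32\int(1-\cos\langle\psi,\xi\rangle)\,d\nu_u
&=\|G_u(\cdot+\xi)-G_u\|_2^2\\
&=\frac L2\|\chi(\cdot+\xi)-\chi\|_2^2\\
&\quad+\int\chi(x)\chi(x+\xi)\|F_u(x+\xi)-F_u(x)\|^2\,dx.
\end{split}
\end{equation}
Take $\xi=t\xi_D$ with $t\ge0$ and $D$ non-empty. Since $|\xi_D|\le2M$ and
$R=2ML$, inequality \eqref{eq:cutoff} bounds the first term by
\[2L\min(1,t/L)^2\le2\min(t,t^p).\]
The second term is bounded by \eqref{eq:lip} and Proposition \ref{prop:board},
because $\int\chi(x)\chi(x+\xi)\,dx\le1$. In the situations of (a) and (b)
respectively, we find that $\int(1-\cos ty_D)\,d\nu_u$ is at most
\[\tfrac18|D|\,t\qquad\mbox{and}\qquad\tfrac18L|D|\,t^p\theta^{1-p}.\]
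If $|y|>\lambda$, the mean of $1-\cos ty$ over $t\in[0,1/\lambda]$ is at least
$1-\sin1>1/7$. Averaging over $t$ thus gives (a) and (b), and the claim is proved.

\subsubsection{End of the proof}

Let $u=u(\bar s,0)$ be given by Theorem \ref{theo:network}, and let $\xi$ be the
unit vector $\xi_{\{e_0\}}$. By \eqref{eq:cutoff},
$\int\chi(x)\chi(x+\xi)\,dx\ge1/2$. Hence \eqref{eq:plancherel} provides a point
$x$ such that $x$ and $x+\xi$ are in $Q$ and
\[\|F_u(x+\xi)-F_u(x)\|^2\le CJ2^{-J/16}L.\]
Put $\mu=\tilde\mu_{u,x}$ and $\mu'=\tilde\mu_{u,x+\xi}$. For small $r$ the
right-hand side is less than $L/2$, so \eqref{eq:gauss} gives
\[\|F(\mu)-F(\mu')\|^2\le CJ2^{-J/16}r^p\le r^pe^{-c\sqrt{\log(1/r)}}.\]
On the other hand, Lemma \ref{lemm:height} and Proposition \ref{prop:board}(iv)
give $\cost(\mu_{u,x},\mu_{u,x+\xi})\ge L$, that is $\wassd_p(\mu,\mu')\ge r$.
Theorem \ref{theo:holder} is proved.

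\begin{proof}[Proof of Corollary \ref{coro:cubes}]
A bi-Lipschitz embedding $I^2\to X$ induces by push-forward a bi-Lipschitz
embedding $\mathscr{W}_2(I^2)\to\mathscr{W}_2(X)$. Compose it with $F$, divide by
the Lipschitz constant, and apply Theorem \ref{theo:holder} with $p=2$ at a fixed
multiple of $r$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:threshold}}

Let $Y$ be a maximal $r$-separated subset of $\mathscr{W}_p(I^2)$, and let $K\ge1$
be a constant to be chosen. Subdividing geodesics shows that
$\|F(\mu)-F(\mu')\|\le2\wassd_p(\mu,\mu')/r$ on $Y$. So $G=\Phi_K\circ F$ satisfies
on $Y$
\[\|G(\mu)-G(\mu')\|^2\le\min\big(4\wassd_p(\mu,\mu')^2/r^2,K\big)
\le4\sqrt K\,\wassd_p(\mu,\mu')^p/r^p.\]
By Proposition \ref{prop:ball}, the restriction of $G$ to $Y$ has an extension
$\tilde G$ that satisfies the last bound everywhere, with $4$ replaced by a
constant $C_2\ge1$.

Let $c$ be the constant of Theorem \ref{theo:holder}, and apply that theorem to a
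multiple of $\tilde G$ at the scale
\[r'=r\,e^{(c/4)\sqrt{\log(1/r)}}.\]
For small $r$ we have $(r'/r)^p\le e^{c\sqrt{\log(1/r')}}$. We thus get two
measures at distance at least $r'$ whose images by $\tilde G$ are at squared
distance at most $C_2\sqrt K$. Replace them by points $\mu,\mu'\in Y$ within
distance $r$. Then $\wassd_p(\mu,\mu')\ge r'-2r$ and
$\|G(\mu)-G(\mu')\|^2\le9C_2\sqrt K$. By \eqref{eq:gauss},
\[\min\big(\|F(\mu)-F(\mu')\|^2,K\big)\le18C_2\sqrt K.\]
The choice $K=(19C_2)^2$ forces $\|F(\mu)-F(\mu')\|\le\sqrt K$. This proves Theorem
\ref{theo:threshold}, with $c/5$ in place of $c$.

\subsection{Proof of Theorem \ref{theo:main}}

We first check that every probability measure on $I^2$ is within distance
$Cn^{-1/4}$ of $\mathscr{A}_n$. Cut $I^2$ into $k^2$ equal squares, where
$k=\lceil n^{1/4}\rceil$, and gather the mass of each square at one of its grid
points. Round these masses down to multiples of $1/n$, and put the remainder, which
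is at most $k^2/n$, at any grid point. Each of these two operations moves the
measure by at most $Cn^{-1/4}$ for $\wassd_2$, hence for $\wassd_p$.

Now let $r=n^{-1/8}$ and $\Lambda=e^{c\sqrt{\log(1/r)}}$, with $c$ as in Theorem
\ref{theo:threshold}. Call a pair of elements of $\mathscr{A}_n$ \emph{near} if
their distance is at most $3r$, and \emph{far} if it is greater than $\Lambda r/2$.

\begin{lemm}\label{lemm:nearfar}
For large $n$, every map $F:\mathscr{A}_n\to H$ satisfies
\[\min_{\mathrm{far}}\|F(\mu)-F(\mu')\|^2
\le C\max_{\mathrm{near}}\|F(\mu)-F(\mu')\|^2.\]
\end{lemm}

\begin{proof}
Let $\pi:\mathscr{W}_p(I^2)\to\mathscr{A}_n$ move each point by at most $r$. It
sends pairs at distance at most $r$ to near pairs, and pairs at distance at least
$\Lambda r$ to far pairs. Apply Theorem \ref{theo:threshold} to multiples of
$F\circ\pi$.
\end{proof}

Suppose that a map $\mathscr{A}_n\to L^1$ multiplies distances by factors in
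$[1/\Delta,1]$. Since $L^1$ distances are squared Hilbert distances, Lemma
\ref{lemm:nearfar} gives $\Lambda r/(2\Delta)\le3Cr$. Hence
$\Delta\ge\Lambda/(6C)$, and Theorem \ref{theo:main} follows.

\section{Size of sketches}

We finally prove Corollary \ref{coro:sketch}, keeping the notation $r$ and
$\Lambda$.

The squared Hilbert semi-distances on the finite set $\mathscr{A}_n$ form a closed
convex cone. By Lemma \ref{lemm:nearfar} and the minimax theorem, there are
symmetric probability distributions on near pairs and on far pairs such that, for
all $F:\mathscr{A}_n\to H$,
\begin{equation}\label{eq:poincare}
\esp_{\mathrm{far}}\|F(\mu)-F(\mu')\|^2
\le C\,\esp_{\mathrm{near}}\|F(\mu)-F(\mu')\|^2.
\end{equation}

We use the direct sum theorem of Andoni, Jayram and P\u{a}tra\c{s}cu \cite{AJP};
see also \cite{AKR}. It applies to any finite metric space satisfying an inequality
of the form \eqref{eq:poincare}. Suppose that two parties hold $k$-tuples $(\mu_i)$
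and $(\mu'_i)$, and must decide, with error probability at most $1/9$, whether all
pairs $(\mu_i,\mu'_i)$ are near or at least one is far. The theorem states that they
need to exchange at least $c_1k$ bits, where $c_1>0$ depends only on the constant
in \eqref{eq:poincare}.

Assume that there is a $(B,\Delta)$-protocol, and let $k=\lfloor B/c_1\rfloor+1$.
It suffices to show that $20k\Delta>\Lambda$, so suppose the contrary. In
particular $k=n^{o(1)}$.

As in Kloeckner's embedding of Hilbert cubes \cite{Kloeckner}, take homotheties
$h_1,\dots,h_k:I^2\to I^2$ of ratio $1/(3k)$ whose images are at mutual distance at
least $2/(3k)$. Encode $(\mu_i)$ by $\bar\mu=\frac1k\sum_i(h_i)_\#\mu_i$. In a
transport from $\bar\mu$ to $\bar\mu'$, the mass that leaves one of the small
squares equals the mass that enters it, and it is cheaper to match these two masses
inside the square. Hence
\[\wassd_p(\bar\mu,\bar\mu')^p=\frac1{k(3k)^p}\sum_{i=1}^k\wassd_p(\mu_i,\mu'_i)^p.\]

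Each party now rounds its measure to $\mathscr{A}_n$, which changes the distance by
at most $Cn^{-1/4}\le r/k$. If all pairs are near, the resulting distance is at
most $2r/k$. If one pair is far, it is at least
\[\frac{\Lambda r}{6k^2}-\frac rk>\Delta\,\frac{2r}k.\]
The protocol therefore decides between the two cases with $B<c_1k$ bits. This
contradiction proves Corollary \ref{coro:sketch}.

\begin{thebibliography}{ANN18}

\bibitem[AMM85]{AMM} I. Aharoni, B. Maurey and B. S. Mityagin, Uniform embeddings
of metric spaces and of Banach spaces into Hilbert spaces, \emph{Israel J. Math.}
52 (1985).

\bibitem[Alm00]{Almgren} F. J. Almgren, \emph{Almgren's big regularity paper},
World Scientific, 2000.

\bibitem[AJP10]{AJP} A. Andoni, T. S. Jayram and M. P\u{a}tra\c{s}cu, Lower bounds
for edit distance and product metrics via Poincar\'e-type inequalities, SODA 2010.

\bibitem[AKR18]{AKR} A. Andoni, R. Krauthgamer and I. Razenshteyn, Sketching and
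embedding are equivalent for norms, \emph{SIAM J. Comput.} 47 (2018).

\bibitem[ANN16]{ANN16} A. Andoni, A. Naor and O. Neiman, Impossibility of sketching
of the 3D transportation metric with quadratic cost, ICALP 2016.

\bibitem[ANN18]{ANN} A. Andoni, A. Naor and O. Neiman, Snowflake universality of
Wasserstein spaces, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem[Bal92]{Ball} K. Ball, Markov chains, Riesz transforms and Lipschitz maps,
\emph{Geom. Funct. Anal.} 2 (1992).

\bibitem[Cha02]{Charikar} M. Charikar, Similarity estimation techniques from
rounding algorithms, STOC 2002.

\bibitem[DM23]{DM} A. Delalande and Q. M\'erigot, Quantitative stability of optimal
transport maps under variations of the target measure, \emph{Duke Math. J.} 172
(2023).

\bibitem[FPP90]{FPP} H. de Fraysseix, J. Pach and R. Pollack, How to draw a planar
graph on a grid, \emph{Combinatorica} 10 (1990).

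\bibitem[GO26]{GO} C. Gartland and M. Ostrovskii, Lower estimates for
$L_1$-distortion of transportation cost spaces, arXiv:2602.14852.

\bibitem[IT03]{IT} P. Indyk and N. Thaper, Fast image retrieval via embeddings,
Workshop on Statistical and Computational Theories of Vision, 2003.

\bibitem[KN06]{KN} S. Khot and A. Naor, Nonembeddability theorems via Fourier
analysis, \emph{Math. Ann.} 334 (2006).

\bibitem[Klo12]{Kloeckner} B. Kloeckner, A generalization of Hausdorff dimension
applied to Hilbert cubes and Wasserstein spaces, \emph{J. Topol. Anal.} 4 (2012),
arXiv:1105.0360.

\bibitem[LM26]{LM} C. Letrouit and Q. M\'erigot, Embedding large subsets of
Wasserstein spaces into Banach spaces, arXiv:2610.12029.

\bibitem[NS07]{NS} A. Naor and G. Schechtman, Planar earthmover is not in $L_1$,
\emph{SIAM J. Comput.} 37 (2007).

\bibitem[NR03]{NR} I. Newman and Y. Rabinovich, A lower bound on the distortion of
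embedding planar metrics into Euclidean space, \emph{Discrete Comput. Geom.} 29
(2003).

\bibitem[Sch38]{Schoenberg} I. J. Schoenberg, Metric spaces and positive definite
functions, \emph{Trans. Amer. Math. Soc.} 44 (1938).

\bibitem[Vil09]{Villani} C. Villani, \emph{Optimal transport, old and new},
Springer, 2009.

\bibitem[Zol16]{Zolotov} V. Zolotov, Markov type constants, flat tori and
Wasserstein spaces, arXiv:1610.04886.

\end{thebibliography}

\end{document}
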